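\documentclass[12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\Tor}{\mathop{\rm Tor}\nolimits}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}

\begin{document}

\title{A sharp homological bound for the complexity of 3-manifolds,
and the complexity and $T$-invariant of Milnor groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that the torsion of the first homology of a closed orientable
irreducible 3-manifold of complexity $n$ has order at most the Fibonacci
number $F_{n+4}$. For each $n$, equality holds for exactly one manifold, a
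lens space. The proof gives the exact complexity of new infinite families of
lens spaces, and determines up to an additive constant that of certain Seifert
manifolds and torus bundles. We also find the asymptotic values, including the
leading constants, of the complexity and of Delzant's $T$-invariant for all
Milnor groups and for finite Abelian groups of bounded rank.
\vspace{2mm}

\noindent MSC (2020): 57K31 (primary), 57Q15, 20F05 (secondary).
\end{abstract}

\section*{Introduction}

A spine of a 3-manifold, or a presentation of a group, bounds its complexity
from above. A bound from below has to take all spines or presentations into
account, and homology is one of the few general tools for doing so. Matveev
and Pervova~\cite{MaPe} showed that a closed orientable irreducible manifold
of positive complexity satisfies
$$c(M)\geqslant 2\log_5|\Tor H_1(M)|+b_1(M)-1.$$
Pervova and Petronio~\cite{PP} used this inequality, and analogues of it for
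groups, to obtain two-sided estimates for certain lens spaces and Seifert
manifolds, and for the complexity and the $T$-invariant of Abelian and Milnor
groups. Their upper and lower bounds differ by a constant factor, and for two
series of Milnor groups by an unbounded one. The aim of this paper is to find
the optimal form of these estimates.

For lens spaces, Matveev~\cite{Ma} and Jaco and Rubinstein~\cite{JR}
conjectured that $c(L_{p,q})=S(p,q)-3$, where $S(p,q)$ is the sum of the
partial quotients of $p/q$. Lackenby and Purcell~\cite{LP} proved this up to a
universal multiplicative constant, and treated all elliptic and Sol manifolds
with the same accuracy; for $L_{p,1}$ see also Cha~\cite{Cha}. Exact values
were obtained for some families with $p$ even by Jaco, Rubinstein and
Tillmann~\cite{JRT1,JRT2} (see also~\cite{Na}), and recently for $L_{3n,1}$ by
Hobkirk and Spreer~\cite{HS}. When $p$ and $q$ are consecutive Fibonacci
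numbers, the Matveev--Pervova inequality gives about $0.598$ times the
conjectured value~\cite{An}.

Our main result (Theorems~\ref{main} and~\ref{fib}) is the inequality
$$|\Tor H_1(M)|\leqslant F_{c(M)+4},$$
which is sharp for every value of $c(M)$. It has no term in $b_1$, but it
raises the coefficient of $\log_2|\Tor H_1(M)|$ from $0.861\ldots$ to the best
possible value $1.440\ldots$ We deduce the conjecture on lens spaces whenever
$p\geqslant F_{S(p,q)}$ (Theorem~\ref{lens}), although not in general. This
covers the Fibonacci lens spaces, and at least a constant times $n^4$ lens
spaces of each large complexity $n$. To our knowledge, no infinite family with
$p$ prime to $6$ had been settled before. We also determine the complexity of
infinitely many of the Seifert manifolds of~\cite{PP} to within one unit, and
that of the torus bundles of~\cite{An} to within seven
(Theorem~\ref{others}).

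For groups, Theorem~\ref{groups} replaces the estimates
of~\cite[Theorems~3.9, 3.10 and~4.7]{PP} by asymptotic equalities, valid for
all Milnor groups with no arithmetic assumption. The relevant quantity turns
out to be the larger of the orders of $G/[G,G]$ and $[G,G]$. Estimates up to
constant factors for a related simplicial invariant appear in~\cite{BBB}.

Several ingredients come from earlier work. Bounding torsion by a determinant
is the method of~\cite{MaPe,PP}. Lemma~\ref{corners} uses Matveev's disc
replacement move, in the manner of~\cite{Ma,MP1}. Proposition~\ref{reduce} is
an algebraic version of the removal of layered solid tori, as
in~\cite{MP1,JRT1}. Sparse determinants have been studied through graphs
in~\cite{BR}, and our short presentations use the addition chains of
Brauer~\cite{Br} and Yao~\cite{Yao}. The main new step is the estimate of Gram
determinants in Proposition~\ref{key}.

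\section{Main definitions}

This section fixes the notation and states the known facts that we use.

\paragraph{Groups}
The \emph{complexity} $c(G)$ is the least total length of the relations in a
finite presentation of $G$. The \emph{$T$-invariant} $T(G)$ is the least value
of $\sum_i\max\{|r_i|-2,0\}$, where the $r_i$ are the relations of such a
presentation~\cite{De}. There is always a presentation with $T(G)$ relations
of length $3$ whose other relations are squares of
generators~\cite[Lemma~2.5]{PP}.

The \emph{Milnor groups} are the finite groups acting freely and linearly on
$S^3$. In the notation of~\cite[Section~3]{PP}, they are the direct products
of one of the groups
$$1,\quad Q_{4n},\quad D_{2^kn},\quad P_{24},\quad P_{48},\quad P_{120},\quad
P'_{8\cdot3^k}$$
with a cyclic group of coprime order. Here
$Q_{4n}=\langle X,Y\,|\,X^2=Y^n,\ XYX^{-1}=Y^{-1}\rangle$, while
$D_{2^kn}=\Z/n\rtimes\Z/2^k$ with $n$ odd and the generator acting by
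inversion, and $P'_{8\cdot3^k}=Q_8\rtimes\Z/3^k$.

\paragraph{3-manifolds}
All manifolds are PL, closed, connected and orientable. A compact polyhedron
is \emph{almost simple} if the link of each point embeds in the complete graph
$K_4$. Its \emph{vertices} are the points with link $K_4$. The
\emph{complexity} $c(M)$ is the least number of vertices of an almost simple
$P\subset M$ whose complement is an open ball; such a $P$ is a \emph{spine}.

The irreducible manifolds of complexity $0$ are $S^3$, $\mathbb{RP}^3$ and
$L_{3,1}$. If $M$ is irreducible and $c(M)=n\geqslant1$, then $M$ has a spine
with $n$ vertices dual to a singular triangulation with one vertex, $n+1$
edges, $2n$ faces and $n$ tetrahedra~\cite[Chapter~2]{Ma}.

A triangulation is \emph{layered} if it is obtained from a one-triangle
M\"obius band by successively attaching tetrahedra along the two triangles of
the boundary torus, and finally folding the boundary onto a M\"obius band. The
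manifold then has Heegaard genus at most one. For $p\geqslant4$, the least
number of tetrahedra in a layered triangulation of $L_{p,q}$ is $S(p,q)-3$,
see~\cite{JR,JRT1}. In particular $c(L_{p,q})\leqslant S(p,q)-3$.

\paragraph{Numbers and determinants}
Let $F_1=F_2=1$, $F_{k+2}=F_{k+1}+F_k$, and $\varphi=(1+\sqrt5)/2$. We write
$\|\cdot\|$ for the Euclidean norm and $\Gamma(\cB)$ for the Gram determinant
of an independent family $\cB$ of vectors. Adding a vector multiplies $\Gamma$
by its squared distance from the span of $\cB$. If a subgroup
$\Lambda\subset\Z^N$ contains $\cB$ and has the same real span, then
\begin{equation}\label{gram}
|\Tor(\Z^N/\Lambda)|^2\leqslant\Gamma(\cB).
\end{equation}
Indeed, the order of the torsion divides all maximal minors of $\cB$, and
$\Gamma(\cB)$ is the sum of their squares.

\section{Lower estimates for 3-manifolds}

This section is devoted to the following result.

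\begin{theorem}\label{main}
Let $M$ be irreducible, with $c(M)=n\geqslant1$. Then either $M$ is a lens
space $L_{p,q}$ with $n=S(p,q)-3$, or
$$|\Tor H_1(M)|<2.85\,\varphi^n.$$
\end{theorem}

We first turn a minimal triangulation into a presentation of $H_1(M)$ whose
relations have squared norm $3$, apart from one \emph{meridian} for each face
that is a M\"obius band. We then select independent relations of squared norm
$3$, at an average cost of $\varphi^2$ each in the Gram determinant. Each
dimension which they leave unfilled saves a factor $2/3$, and these savings
pay for the meridians.

\paragraph{Minimal triangulations}
Fix a spine $P$ with $n$ vertices and its dual triangulation. Each face reads
a cyclic word of length $3$ in the oriented edges, defined up to inversion,
and each corner of a face joins two ends of edges.

Suppose a face reads $aaa$. Its regular neighbourhood has first homology
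$\Z/3$ and Euler characteristic $1$, so it is bounded by one sphere. By
irreducibility $H_1(M)=\Z/3$, and the theorem holds. We assume from now on
that there is no such face.

The region $R_a$ of $P$ dual to an edge $a$ is an abstract polygon. Its
vertices correspond to the edges of tetrahedra identified to $a$, and its
sides to the occurrences of $a$ in faces. A \emph{M\"obius face} is one
reading $aab$ with $b\ne a^{\pm1}$. Its \emph{chord} is the segment in $R_a$
joining the midpoints of the two corresponding sides.

\begin{lemma}\label{corners}
\begin{enumerate}
\item No corner joins an end of an edge to itself. Hence a face with a
repeated edge is a M\"obius face.
\item Two ends of different edges are joined by at most one corner.
\item The chords of two M\"obius faces do not cross.
\end{enumerate}
\end{lemma}

\begin{proof}
A failure of one of the assertions gives a cycle of $\ell\leqslant2$ corners
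through $\ell$ different ends. In the third case we take the corners $aa$ of
the two faces. When $\ell=2$ the corners lie in different faces: in the second
case this is because two corners of one face involve opposite ends of the edge
between them.

For each end in the cycle, draw an arc in the dual region between the two
sides given by the adjacent corners. Two arcs lie in the same region only in
the third case. There they match the four sides differently from the crossing
chords, so they can be drawn disjoint. The arcs thus form a simple closed
curve $\gamma\subset P$ crossing the singular set $\ell$ times. Pushing each
arc off $P$ towards its end gives a simple closed curve in the link of the
vertex of the triangulation. So $\gamma$ bounds a disc $D$ with
$D\cap P=\gamma$. The polyhedron $P\cup D$ is almost simple, it has $n+\ell$
vertices, and its complement consists of two balls.

Consider the two regions of $P\cup D$ contained in $P$ and adjacent to one of
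the arcs. In the transverse direction of $D$ they face different balls, and in
the opposite direction they face the same ball. One of them therefore
separates the two balls. This region is an open disc whose closure contains
all $\ell$ new vertices. It also contains an old vertex, since the endpoints
of the arcs lie on different sides of the polygon. Removing the region leaves
an almost simple spine with fewer than $n$ vertices, which is impossible.
\end{proof}

\paragraph{Labelled systems}
Take finitely many disjoint tetrahedra, whose 2-faces we call
\emph{triangles}, and a set $E$ of \emph{letters}. Label each oriented edge by
a letter or its inverse, so that reversing an edge inverts its label. We write
$e_{ij}$ for the label from vertex $i$ to vertex $j$, and regard labels also
as signed basis vectors of $\Z^E$. A triangle reading $uvw$ has the
\emph{vector} $u+v+w$, defined up to sign. With suitable signs, the four
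vectors of a tetrahedron add up to zero. A tetrahedron is \emph{generic} if it
carries six different letters.

\begin{definition}
A \emph{system} is such a labelled collection, with its triangles matched in
pairs, satisfying the following conditions.
\begin{enumerate}
\item[(S1)] Each triangle carries three different letters. Paired triangles
either read the same word (a \emph{straight} pair), or read $uvw$ and $vuw$
(a \emph{twisted} pair).
\item[(S2)] Two triangles with a common subword of length $2$ form a straight
pair. Words are taken cyclically and up to inversion.
\item[(S3)] The tetrahedra are connected through the pairs. Every letter
occurs, and any two edges carrying it are joined by a sequence of such edges
in which consecutive terms lie on paired triangles.
\end{enumerate}
Each twisted pair comes with a \emph{meridian}
$\mu=\alpha u+\beta v+\gamma w\in\Z^E$ and a \emph{level} $k\geqslant0$. We
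require that the \emph{weights} $|\beta-\gamma|$, $|\gamma-\alpha|$,
$|\alpha-\beta|$, in increasing order, be at most $F_{k+1},F_{k+2},F_{k+3}$.
The \emph{group} of the system is the quotient of $\Z^E$ by the vectors of all
triangles and by all meridians.
\end{definition}

The weights are the numbers $|\det(\mu,u)|$, $|\det(\mu,v)|$, $|\det(\mu,w)|$,
computed in the rank-two lattice $\langle u,v,w\rangle/(u+v+w)$.

\begin{proposition}\label{reduce}
Either the triangulation is layered, or $H_1(M)$ is the group of a system with
$t$ tetrahedra and $m$ twisted pairs, of levels $k_1,\dots,k_m$, such that
\begin{equation}\label{count}
|E|=t+1+m,\qquad t+k_1+\dots+k_m=n,
\end{equation}
and all triangles of twisted pairs lie on generic tetrahedra.
\end{proposition}

\begin{proof}
Let $m$ be the number of M\"obius faces. Cut the polygons $R_a$ along the
chords, which are disjoint by Lemma~\ref{corners}, and let $E$ be the set of
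the $n+1+m$ pieces. Label each edge of a tetrahedron by the piece containing
the corresponding polygon vertex, with the orientation of $a$. Pair the
triangles as in the triangulation.

A face which is not a M\"obius face gives a straight pair. Consider a face
$aab$, and let $a',a''$ be the pieces adjacent to its chord. Since $M$ is
orientable, a positive rotation about $a$ crosses the face in the same
transverse direction at both occurrences of $a$. The two triangles therefore
read $a'a''b'$ and $a''a'b'$, where $b'$ comes from $b$. We give this twisted
pair the meridian $a'-a''$, with weights $1,1,2$, and the level $0$. The
meridians identify all pieces of each polygon, so the group is $H_1(M)$.

Condition (S1) is now clear, and (S3) follows by going around the boundary of
each piece. For (S2), suppose two triangles share a subword $uv$. If $u,v$
come from different edges, the triangles come from the same face by
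Lemma~\ref{corners}(2). The same holds if $u,v$ come from one edge, since two
pieces share at most one chord. The triangles of a twisted pair have no common
subword of length $2$, so the pair is straight.

Next suppose that a triangle of a twisted pair of level $k$ lies on a
non-generic tetrahedron $\Delta$. By (S1), two edges with the same letter are
opposite. We can thus number the vertices so that the triangle is $012$ and
$e_{01}=e_{23}=u$. Put $v=e_{12}$, $p=e_{02}$ and $q=e_{03}$. The partner of
$012$ reads $vup^{-1}$, and $123$ contains $vu$. By (S2) the partner is $123$,
so $e_{13}=p$. By (S3) the letter of $v$ occurs only on the edge $12$. The
triangles $013$ and $023$ read $upq^{-1}$ and $puq^{-1}$.

If one of these last two triangles belongs to a twisted pair, they are paired
with each other by (S2), and $\Delta$ is the only tetrahedron. Call this the
terminal case. Otherwise both have straight partners on other tetrahedra. We
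then delete $\Delta$ and the letter of $v$, and declare these partners to be a
twisted pair. Its meridian is the old one with $v$ replaced by $p-u$. The
group and (S1)--(S3) are preserved. The weights of $u$ and $p$ are unchanged,
and that of $q$ is at most their sum. So we can give the new pair the level
$k+1$, which preserves~\eqref{count}.

Perform this operation on one twisted pair for as long as possible, then on
the next, and so on. Generic tetrahedra are never deleted, so we obtain the
required system unless the terminal case occurs. If it does, no tetrahedron
was generic, and we were still treating the first pair. The deletions then
exhibit the triangulation as layered.
\end{proof}

\paragraph{Gram determinants}
Given an independent family of integer vectors of squared norm $3$, join two
of them if they are not orthogonal. The \emph{components} of the family are
those of this graph. Put $\rho_k=F_{2k+2}/F_{2k}$, so that $\rho_1=3$,
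$\rho_k=3-1/\rho_{k-1}$ and $\rho_k>\varphi^2$.

\begin{lemma}\label{connected}
In a connected family of $k$ such vectors, each vector has squared distance at
most $\rho_k$ from the span of the others.
\end{lemma}

\begin{proof}
We use induction, the case $k=1$ being clear. Suppose $g$ has two neighbours
$f,f'$, with signs chosen so that $g\cdot f,\ g\cdot f'\geqslant1$. By
independence $f\cdot f'\leqslant2$. The projection of $g$ to $f+f'$ then has
squared norm at least $4/10$, and $3-2/5<\varphi^2$.

If $g$ has a single neighbour $f$, the other $k-1$ vectors form a connected
family. Let $\bar f$ be the part of $f$ orthogonal to the remaining $k-2$
vectors. Then $\|\bar f\|^2\leqslant\rho_{k-1}$ and
$|g\cdot\bar f|=|g\cdot f|\geqslant1$. The squared distance is thus at most
$3-1/\rho_{k-1}$.
\end{proof}

To absorb the excess of $\rho_k$ over $\varphi^2$, set
$\psi(k)=(1-\varphi^{-4k-4})^{-1}$. This function is decreasing and greater
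than $1$. Moreover $\psi(0)=\varphi^2/\sqrt5$, and Binet's formula gives
$\rho_k\psi(k)=\varphi^2\psi(k-1)$. Let $\Psi(\cB)$ be the product of
$\psi(|C|)$ over the components $C$ of $\cB$.

\begin{lemma}\label{add}
Add to $\cB$ an integer vector $g$ of squared norm $3$ outside its span. If
$g$ is orthogonal to $\cB$, then $\Gamma\Psi$ is multiplied by
$\varphi^2\psi(0)$. Otherwise $\Psi$ does not increase, and $\Gamma\Psi$ is
multiplied by at most $\varphi^2$.
\end{lemma}

\begin{proof}
In the first case the factor is $3\psi(1)=\varphi^2\psi(0)$. In the second,
let the component of $g$ have size $k$. It absorbs at least one old component,
of size at most $k-1$. So $\Psi$ is multiplied by at most $\psi(k)/\psi(k-1)$,
and $\Gamma$ by at most $\rho_k$.
\end{proof}

Now fix a system and a subspace $V\subset\R^E$. Call a tetrahedron
\emph{complete} if its four vectors lie in $V$. For a triangle with vector
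$f\in V$, let $\Pi_f$ be the plane of vectors supported on its three letters
and orthogonal to $f$. Let $\lambda(f)=(\lambda_1,\lambda_2)$, with
$1\geqslant\lambda_1\geqslant\lambda_2\geqslant0$, be the eigenvalues of the
quadratic form $\dist(\cdot,V)^2$ on $\Pi_f$. They do not increase when $V$
grows. Inequalities between pairs are meant termwise.

\begin{lemma}\label{eigen}
Let $f$ be a triangle of a complete tetrahedron $\Delta$.
\begin{enumerate}
\item If $\Delta$ is generic, then $\lambda(f)\leqslant(3/4,3/4)$.
\item If $\Delta$ is not generic, then $\lambda(f)\leqslant(1,1/3)$.
\item Suppose the triangle $012$ of $\Delta$ is paired with a triangle of a
complete generic tetrahedron in which the letters of $e_{03},e_{13},e_{23}$ do
not occur. If $f$ is not $012$, then $\lambda(f)\leqslant(11/15,3/5)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\xi\in V^\perp$, let $\xi_f\in\Pi_f$ be its restriction to the letters of
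$f$. The distance of $y\in\Pi_f$ from $V$ is the maximum of $y\cdot\xi_f$ over
$\xi\in V^\perp$ with $\|\xi\|\leqslant1$. To prove
$\lambda(f)\leqslant(\alpha,\beta)$, it is therefore enough to bound
$\|\xi\|^2$ from below by a quadratic form in $\xi_f$ with eigenvalues
$1/\alpha,1/\beta$. As $\Delta$ is complete, its vertices have \emph{heights}
$h_i$, unique up to a common constant, with $\xi\cdot e_{ij}=h_j-h_i$.

(1) Let $f$ be $012$. Then
$\|\xi\|^2\geqslant\|\xi_f\|^2+\sum_{i=0}^2(h_3-h_i)^2
\geqslant\frac43\|\xi_f\|^2$.

(2) We may assume that $f$ is $012$ and $e_{01}=e_{23}$. The vector
$y=e_{01}+e_{02}$ lies in $\Pi_f$, has squared norm $2$, and is congruent to
$e_{03}$ modulo $V$. If the letter of $e_{03}$ is not in $f$, then
$\|\xi\|^2\geqslant\|\xi_f\|^2+(y\cdot\xi_f)^2$, a form with eigenvalues $1$
and $3$. Otherwise $e_{03}=\pm e_{12}$. Then $y-e_{03}\in V$ is supported on
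the letters of $f$ and is not a multiple of $f$, so $\lambda_2=0$.

(3) Let $f$ be $013$, and write $(h_0,h_1,h_2,h_3)=(-s,s,z,y)$. Using the
inequality in (1) for the other tetrahedron, we get
$$\|\xi\|^2\geqslant\tfrac43(6s^2+2z^2)+2s^2+2y^2+(y-z)^2
\geqslant10s^2+\tfrac{30}{11}y^2,$$
whereas $\|\xi_f\|^2=6s^2+2y^2$.
\end{proof}

\paragraph{Three moves}
A \emph{state} consists of a set $L\subset E$ and an independent family $\cB$
of vectors of triangles, all supported on $L$. Let $V$ be the span of $\cB$,
and put
$$d=|L|-|\cB|,\qquad
\Phi=\Gamma(\cB)\,\Psi(\cB)\,\varphi^{-2|\cB|}\,(3/2)^d.$$
We enlarge states by the following moves. The \emph{cost} of a move is the
factor by which it multiplies $\Phi$.

\emph{Closing.} Add to $\cB$ a triangle which is supported on $L$ and does not
lie in $V$. Since $d$ drops by $1$, Lemma~\ref{add} bounds the cost by
$\frac23\psi(0)<0.79$.

\emph{Extension.} Take a triangle $g$, not orthogonal to $V$, with exactly one
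letter outside $L$. Add $g$ to $\cB$ and the letter to $L$. The cost is at
most $1$. It is smaller if $g$ is not orthogonal to some triangle of a
complete generic tetrahedron. Indeed, the vectors $f_i$ of that tetrahedron
add up to zero, so $g\cdot(f_i-f_j)\geqslant2$ for some $i,j$. As
$\|f_i-f_j\|^2=8$, we get $\dist(g,V)^2\leqslant5/2$, and the cost is at most
$5/(2\varphi^2)<0.96$.

\emph{Branching.} Take a tetrahedron $\Delta$ whose triangle $f=012$ is paired
with a triangle of a complete tetrahedron, called its \emph{predecessor}.
Suppose that the letters of $x_i=e_{i3}$, for $i=0,1,2$, all lie outside $L$.
Add them to $L$, and add $e_{01}+x_1-x_0$ and $e_{12}+x_2-x_1$ to $\cB$. The
tetrahedron $\Delta$ is generic and becomes complete, and $d$ grows by $1$.

Neither of the two new vectors is orthogonal to $f$, so $\Psi$ does not
increase. Their projections to $V^\perp$ have Gram matrix $A+A'$, where
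$A=\left(\begin{smallmatrix}2&-1\\-1&2\end{smallmatrix}\right)$ and $A'$ is
the matrix of $\dist(\cdot,V)^2$ in the basis $e_{01}-f/3$, $e_{12}-f/3$ of
$\Pi_f$. This basis has Euclidean Gram matrix $A/3$, of determinant $1/3$.
Hence $\Gamma$ is multiplied by $(3+\lambda_1)(3+\lambda_2)/3$, with
$\lambda(f)$ taken before the move. The cost is at most
$(3+\lambda_1)(3+\lambda_2)/(2\varphi^4)$, which gives:
\begin{equation}\label{table}
\begin{array}{c|cccc}
\lambda(f)\leqslant&(3/4,3/4)&(1,1/3)&(11/15,3/5)&(1,0)\\ \hline
\text{cost}<&1.03&1&1&0.88
\end{array}
\end{equation}

The next lemma shows that a move is always available. The one after it serves
to compensate for the entry $1.03$.

\begin{lemma}\label{continue}
Let a triangle $f$ of an incomplete tetrahedron $\Delta$ be paired with a
triangle of a complete tetrahedron $\Delta^-$. Then one can perform a closing,
or an extension by a triangle not orthogonal to some triangle of $\Delta^-$,
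or a branching at $\Delta$ with predecessor $\Delta^-$.
\end{lemma}

\begin{proof}
Consider the letters on the three edges of $\Delta$ outside $f$. If all lie in
$L$ we can close, and if none does we can branch. Otherwise some triangle $g$
of $\Delta$ has exactly one letter outside $L$.

Suppose $g$ is orthogonal to all triangles of $\Delta^-$. It shares a letter
with $f$, and hence exactly two. Number the vertices of $\Delta^-$ so that the
partner of $f$ is $012$ and the shared letters are those of $u=e_{01}$ and
$w=e_{12}$. The restriction of $g$ to $L$ is then $\pm(u-w)$. By (S1) the edge
$13$ carries neither of these letters. Orthogonality to $013$ and $123$ thus
forces $e_{30}=w$ and $e_{23}=u$. These triangles then read $wue_{13}$ and
$wue_{13}^{-1}$, contradicting (S2).
\end{proof}

\begin{lemma}\label{stall}
Suppose a branching at $\Delta$ has just been performed. If a triangle of
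$\Delta$ other than $012$ forms a straight pair with a triangle of a complete
tetrahedron $\Delta'$, then that branching had cost less than $0.88$.
\end{lemma}

\begin{proof}
Let $L,V$ refer to the state before the branching, and let $V'$ be the new
span, so that $V'\cap\R^L=V$. We have $\Delta'\ne\Delta$ because $\Delta$ is
generic. We may assume that the triangle is $013$, and call the vertices of
$\Delta'$ accordingly $0,1,3,4$. The vector $\xi=x_0+x_1+x_2$ is orthogonal to
$V'$. Its heights on $\Delta'$ are $h_0=h_1=0$, $h_3=1$, and $h_4\in\{0,1\}$.

If $h_4=0$, then $e_{43}=x_2$ by (S1). By (S2), the triangles $043$ and $143$
read the same words as $023$ and $123$. Hence $014$ reads the same word as
$012$, and these two are paired. So $\Delta'$ is the predecessor of $\Delta$.
This is impossible, since the letter of $x_0$ is not in $L$.

Thus $h_4=1$, so $e_{04}=x_i$ and $e_{14}=x_j$, where $(i,j)$ is $(1,0)$,
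$(1,2)$ or $(2,0)$ by (S1). Subtracting the vectors of $014$ and $ij3$ gives
$e_{01}-e_{ij}\in V'\cap\R^L=V$. This vector is supported on the letters of
$f=012$ and is not a multiple of $f$. So $\lambda_2(f)=0$,
and~\eqref{table} applies.
\end{proof}

\paragraph{The torsion estimate}
We can now combine the moves.

\begin{proposition}\label{key}
The group $H$ of a system as in Proposition~\ref{reduce} satisfies
$|\Tor H|^2\leqslant\frac9{20}\varphi^{2n+6}$.
\end{proposition}

\begin{proof}
Start with the letters of one tetrahedron and a maximal independent family of
its vectors. We claim that
$$\Phi\leqslant\Phi_0:=\tfrac94\psi(0)^2=\tfrac9{20}\varphi^4=3.084\ldots$$
For a generic tetrahedron $\Gamma=16$ and $d=3$, so
$\Phi=54\psi(3)\varphi^{-6}<3.02$. For a non-generic one, a vector of $\R^L$
orthogonal to $V$ is determined by its heights, and these satisfy a
non-trivial linear condition. So $d\leqslant2$. Moreover, three vectors of the
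tetrahedron cannot be mutually orthogonal, for the fourth would have squared
norm $9$. The claim then follows from Lemma~\ref{add}.

While some tetrahedron is incomplete, (S3) and Lemma~\ref{continue} provide a
move. Its cost is at most $1$, unless it is a branching with generic
predecessor. After such a branching, at $\Delta$ say, we proceed as follows.

If the three triangles of $\Delta$ other than $012$ all belong to twisted
pairs, we \emph{mark} these pairs and stop. Otherwise we choose one of them
with a straight partner, lying on $\Delta'$. If $\Delta'$ is complete, we
stop. If not, we perform the move given by Lemma~\ref{continue} for $\Delta'$
and its complete neighbour $\Delta$. After a closing or an extension we stop.
After a branching we repeat this paragraph with $\Delta'$ in place of
$\Delta$.

In such a run the first branching costs less than $1.03$. Each later one costs
less than $1$, by Lemma~\ref{eigen}(3). If the run ends without marking, its
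last move costs less than $0.96$; when $\Delta'$ is complete this is
Lemma~\ref{stall}. The total cost is then less than $1$. If the run ends by
marking, its cost is less than $1.03$, and the three marked pairs have
$\lambda_1\leqslant11/15$ by Lemma~\ref{eigen}(3). These pairs are distinct
and contain letters just added to $L$, so no pair is marked twice.

Eventually all tetrahedra are complete and $L=E$. If $j$ runs ended by
marking, then $\Phi\leqslant1.03^j\Phi_0$. There are $2t$ pairs, each with one
vector up to sign. Choose $t-1$ of them forming a spanning tree on the
tetrahedra. Working inwards from the leaves, we can express their vectors
through the others. Hence $|\cB|\leqslant t+1$, and $d\geqslant m$
by~\eqref{count}. Since $\Psi\geqslant1$, we obtain
$$\Gamma(\cB)\leqslant1.03^j\,\Phi_0\,\varphi^{2t+2}(2/3)^m.$$

Let $\mu$ be the meridian of a pair of level $k$ with vector $f$. The squared
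norm of its projection to $\Pi_f$ is one third of the sum of the squared
weights. This is at most $2\varphi^{2k}$, because
$\|(F_{k+1},F_{k+2},F_{k+3})\|\leqslant\sqrt6\,\varphi^k$ holds for $k=0,1$,
and then for all $k$ by the triangle inequality. The triangles of the pair lie
on generic tetrahedra, so Lemma~\ref{eigen}(1) gives
$\dist(\mu,V)^2\leqslant\frac32\varphi^{2k}$. For a marked pair this bound
improves by the factor $\frac{11}{15}\cdot\frac43=\frac{44}{45}$.

Now add meridians to $\cB$ until it spans the same real space as all the
relations. The bounds just found exceed $1$, so we may also include those of
the unused meridians. By~\eqref{gram} and~\eqref{count},
$$|\Tor H|^2\leqslant\big(1.03\,(44/45)^3\big)^j\,\Phi_0\,
\varphi^{2t+2+2(k_1+\dots+k_m)}\leqslant\Phi_0\,\varphi^{2n+2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If the triangulation is layered, then $M=L_{p,q}$ with $p\geqslant4$, and
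$S(p,q)-3\leqslant n=c(M)\leqslant S(p,q)-3$. Otherwise
Propositions~\ref{reduce} and~\ref{key} apply, and
$3\varphi^3/\sqrt{20}=2.841\ldots<2.85$.
\end{proof}

\section{Abelian and Milnor groups}

This section is independent of the previous one. For a finite group $G$, put
$$\nu(G)=\max\big\{\,|G/[G,G]|,\ |[G,G]|\,\big\}.$$

\begin{theorem}\label{groups}
Let $G$ range over the Milnor groups, or over the finite Abelian groups of
rank at most a fixed number. Then, as $|G|\to\infty$,
$$c(G)=\big(\tfrac52+o(1)\big)\log_2\nu(G),\qquad
T(G)=\big(1+o(1)\big)\log_2\nu(G).$$
\end{theorem}

\paragraph{Relation matrices}
The \emph{length} of an integer row is the sum of the absolute values of its
entries. The \emph{cokernel} of a matrix with $N$ columns is the quotient of
$\Z^N$ by its rows. Put $B(1)=1$, $B(2)=3/2$, and $B(\ell)=\ell-1$ for
$\ell\geqslant3$. One checks that $\ell/2\leqslant B(\ell)\leqslant2^{2\ell/5}$,
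with equality on the right for $\ell=5$.

\begin{lemma}\label{matrix}
For all positive integers $s,R$ there is a constant $K$ with the following
property. Suppose an integer matrix with non-zero rows of lengths $\ell_i$ has
finite cokernel, and let $A$ be a quotient of the cokernel generated by $s$
elements. Then
$$|A|\leqslant K\cdot2^{\sum_i\ell_i/R}\prod_iB(\ell_i).$$
\end{lemma}

\begin{proof}
Discarding rows, we may assume that the matrix $Y$ is square and non-singular.
Form a graph on the columns, with a loop for each row having one non-zero
entry and an edge for each row having two. The rows are independent, so each
component $C$ is a tree or has exactly one cycle. Let $Y_C$ be its block, and
let $W_C$ be the product of the $B(\ell_i)$ over its rows.

Let $C$ be a tree. The signed maximal minors $m_v$ of $Y_C$, for $v\in C$,
form a vector in its kernel. Up to sign, $m_v$ is the product over all edges
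of the entry at the end farther from $v$. So $\theta_v=|m_v|/W_C\leqslant1$.
Take two vertices with $\theta_u\geqslant\theta_v$, and an edge between them
whose entries have absolute values $a\geqslant b$. Then
$\theta_u\leqslant a/B(a+b)$ and $\theta_v\leqslant b/B(a+b)$. We have
$a+b\leqslant\frac32B(a+b)$ and $a+2b\leqslant2B(a+b)$. Hence the values of
$\theta$ at two different vertices add up to at most $3/2$, and at three to at
most $2$.

If $C$ has a cycle, expand $\det Y_C$ along a row of the cycle. The other rows
form a tree, and $\ell\leqslant2B(\ell)$, so $|\det Y_C|\leqslant2W_C$.

Let $Z$ be the square matrix with a column for each tree $C$, a row for each
row $y$ of $Y$ having at least three non-zero entries, and entries
$\sum_{v\in C}y_vm_v/W_C$. In each tree, replace one column of $Y$ by the
combination of its columns with coefficients $m_v$. This makes the matrix
block triangular, and shows that
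$$|\det Y|=|\det Z|\prod_{C\text{ a tree}}W_C
\prod_{C\text{ with a cycle}}|\det Y_C|.$$
If $y$ has length $\ell$, the corresponding row of $Z$ is a sum of $\ell$
vectors, each of which is zero or $\pm\theta_v$ times a coordinate vector.
Three of them come from different columns $v$. Their sum has norm at most
$\max\{2,\sqrt{9/4+1},\sqrt3\}=2$. The row thus has norm at most
$\ell-1=B(\ell)$, and Hadamard's inequality bounds $|\det Z|$ by the product
of these numbers.

Call a component with a cycle \emph{small} if its rows have total length at
most $R$, so that $|\det Y_C|\leqslant2^R$. The columns of the small
components generate a subgroup $A_0\subset A$ of exponent dividing $(2^R)!$.
Hence $|A_0|\leqslant K:=((2^R)!)^s$. The group $A/A_0$ is a quotient of the
cokernel of $Y$ with the rows and columns of these components deleted. Its
order is therefore at most the displayed product with the small components
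omitted. At most $\sum_i\ell_i/R$ components with a cycle remain, and the
lemma follows.
\end{proof}

\paragraph{Short presentations}
The upper bounds rest on the fact that several powers of one generator cost
hardly more than a single power~\cite{Br,Yao}.

\begin{lemma}\label{powers}
Suppose the relations of a presentation of $G$ have bounded total length,
apart from a bounded number of subwords $z^{\pm e}$, where $z$ is one fixed
generator and $0\leqslant e\leqslant\nu$. Then, as $\nu\to\infty$,
$$c(G)\leqslant(\tfrac52+o(1))\log_2\nu,\qquad
T(G)\leqslant(1+o(1))\log_2\nu.$$
\end{lemma}

\begin{proof}
Let $b\in\{2,4\}$ and $z_0=z$. Introduce generators $z_i$ with relations
$z_i=z_{i-1}^b$, for $1\leqslant i\leqslant\log_b\nu$. For $b=4$ these have
total length at most $\frac52\log_2\nu$. For $b=2$ they contribute at most
$\log_2\nu$ to $T$.

Put $h=\lfloor\frac12\log_b\log_b\nu\rfloor$, and write each exponent as
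$e=\sum_jd_jb^{hj}$ with $0\leqslant d_j<b^h$. Starting from the empty word
$u_{b^h}$, introduce generators $u_d=u_{d+1}\prod_{j:\,d_j=d}z_{hj}$ for
$d=b^h-1,\dots,1$. Then $z^e$ can be replaced by $u_1\cdots u_{b^h-1}$. The
additional length is $O(b^h+(\log\nu)/h)=o(\log\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{groups}]
\emph{Upper bounds.} Lemma~\ref{powers} applies directly to cyclic groups and
to their products with $P_{24}$, $P_{48}$, $P_{120}$. It also applies to
$P'_{8\cdot3^k}\times\Z/q=Q_8\rtimes\Z/3^kq$. For an Abelian group we apply it
to each cyclic factor and add a bounded number of commutators.

The remaining groups are $Q_{4n}\times\Z/q$ and
$D_{2^kn}\times\Z/s=\Z/n\rtimes\Z/4q$, where $q=2^{k-2}s$ in the second case.
Both have $|[G,G]|=n$ and $|G/[G,G]|=4q$, with $n,q$ coprime. We claim that
both have the presentation
$$\langle x,z\ |\ x^2=z^n,\ xz^qx^{-1}=z^{-q}\rangle,$$
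to which the lemma applies. In the presented group, $z^n$ is central and $x$
inverts $z^q$. So $\langle z\rangle$ is normal of index at most $2$, and
$z^{2nq}=1$. The order is thus at most $4nq=|G|$, and it suffices to find
generators of $G$ satisfying the relations. In the first case take $x=Xa^n$
and $z=Ya^2$, where $a$ generates $\Z/q$. In the second take $x=X^n$ and
$z=YX^2$, where $X$ and $Y$ generate $\Z/4q$ and $\Z/n$.

\emph{Lower bounds.} To estimate $c(G)$, take a shortest presentation of
$H=G$. To estimate $T(G)$, take a presentation with $T(G)$ relations of length
$3$ and some relations $x^2$, and set all these generators $x$ equal to $1$.
This presents a group $H=G/N$ with $T(G)$ relations of length at most $3$. The
subgroup $N$ is central and of bounded order, because the only possible
involution in a Milnor group is the antipodal map.

We claim that there is a matrix, with rows no longer than the corresponding
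relations, whose cokernel is finite and has a quotient of bounded rank and of
order at least a fixed positive multiple of $\nu(G)$. If $\nu(G)=|G/[G,G]|$,
the matrix of exponent sums will do.

Otherwise, for large $|G|$, we are in one of the last two families and
$\nu(G)=n$. Then $G$ maps onto the dihedral group of order $2n$. Hence $H$
maps onto $\Z/n'\rtimes\{\pm1\}$, with $n'\in\{n,n/2\}$. Write this map as
$(\delta,\varepsilon)$, so that
$\delta(gg')=\delta(g)+\varepsilon(g)\delta(g')$. Let $a_1,a_2,\dots$ be the
generators, with $\varepsilon(a_1)=-1$. After an automorphism of the dihedral
group we have $\delta(a_1)=0$, and the other $\delta(a_j)$ generate $\Z/n'$.

Expanding $\delta(r_i)$ by the above rule (Fox calculus) gives an integer
combination of $\delta(a_2),\delta(a_3),\dots$ of length at most $|r_i|$. The
matrix of these coefficients has $\Z/n'$ as a quotient of its cokernel. A real
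vector in its kernel defines a map $H\to\R$ obeying the same rule and
vanishing at $a_1$. Since $H$ is finite, averaging shows that this map is a
multiple of $1-\varepsilon$, hence zero. So the cokernel is finite, and the
claim is proved.

For each fixed $R$, Lemma~\ref{matrix} now gives
$$\log_2\nu(G)\leqslant\Big(\frac25+\frac1R\Big)c(G)+O(1),\qquad
\log_2\nu(G)\leqslant\Big(1+\frac3R\Big)T(G)+O(1).$$
As $R$ is arbitrary and $\nu(G)\geqslant\sqrt{|G|}$, the theorem follows.
\end{proof}

\section{Exact and almost exact values}

We now draw the consequences of Theorem~\ref{main}. We use the inequality
$F_{n+4}\geqslant3\varphi^n$, which holds for all $n\geqslant0$ by induction.

\paragraph{Lens spaces}
If $p$ is close enough to the largest value allowed by $S(p,q)$, the
complexity is determined.

\begin{theorem}\label{lens}
Let $p\geqslant4$ and $S=S(p,q)$. If $p\geqslant2.85\,\varphi^{S-4}$, and in
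particular if $p\geqslant F_S$, then $c(L_{p,q})=S-3$.
\end{theorem}

\begin{proof}
Otherwise $1\leqslant c(L_{p,q})\leqslant S-4$, and Theorem~\ref{main} gives
$p<2.85\,\varphi^{S-4}$.
\end{proof}

\begin{theorem}\label{fib}
Every closed orientable irreducible 3-manifold $M$ satisfies
$$|\Tor H_1(M)|\leqslant F_{c(M)+4}.$$
For each $n\geqslant0$, the lens space $L_{F_{n+4},F_{n+3}}$ has complexity
$n$, and it is the only such manifold of complexity $n$ for which equality
holds.
\end{theorem}

\begin{proof}
For $n=0$ we inspect $S^3$, $\mathbb{RP}^3$ and $L_{3,1}$. Let $n\geqslant1$.
Since $S(F_{n+4},F_{n+3})=n+3$, Theorem~\ref{lens} gives the complexity of the
stated lens space. By Theorem~\ref{main}, it remains to consider $L_{p,q}$
with $S(p,q)=n+3$.

By the Euclidean algorithm, the pair $\{q,p-q\}$ is obtained from $\{1,1\}$ in
$n+1$ steps, each replacing one entry by the sum of both. After $j$ steps the
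smaller entry is at most $F_{j+1}$ and the larger is at most $F_{j+2}$. Hence
$p\leqslant F_{n+4}$, with equality only if $\{q,p-q\}=\{F_{n+2},F_{n+3}\}$.
\end{proof}

\begin{example}
Let $p/q$ have four partial quotients equal to $2$ and all others equal to
$1$. Then $p$ is the upper left entry of the corresponding product of the
matrices $A_a=\left(\begin{smallmatrix}a&1\\1&0\end{smallmatrix}\right)$. The
powers $\varphi^{-j}A_1^j$ tend to the orthogonal projection onto the unit
vector $e$ proportional to $(\varphi,1)$, and $e\cdot A_2e=2\varphi^2/\sqrt5$.
So, as the four $2$'s move away from each other and from the ends, $p/F_S$
tends to $16\varphi/25>1$. A lens space comes from a bounded number of such
expansions. Theorem~\ref{lens} therefore applies to at least a constant times
$n^4$ lens spaces of each large complexity $n$.
\end{example}

\paragraph{Seifert manifolds and torus bundles}
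For coprime $p>q\geqslant1$, let $M_{p,q}=(S^2;(2,1),(2,1),(p,q),-1)$. This is
the second family of~\cite[Theorem~4.5]{PP}, where the lower bound is
$2\log_5q$. Its fundamental group is non-Abelian, $|H_1(M_{p,q})|=4q$, and
$c(M_{p,q})\leqslant S(p,q)+1$; see~\cite{MP2} and the proof of that theorem.

Let $N_k$ be the torus bundle with monodromy
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)^k$.
Anisov~\cite{An} gives $1.19k<c(N_k)\leqslant2k+5$, and conjectures that the
upper bound is exact.

\begin{theorem}\label{others}
\begin{enumerate}
\item We have $c(M_{p,q})>\log_\varphi q+0.7$. For $k\geqslant5$,
$$k\leqslant c(M_{F_{k+1},F_k})\leqslant k+1.$$
\item For $k\geqslant2$ we have $2k-2\leqslant c(N_k)\leqslant2k+5$.
\end{enumerate}
\end{theorem}

\begin{proof}
These manifolds are irreducible and are not lens spaces, so the inequality of
Theorem~\ref{main} holds for them. The first estimate follows from
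$\log_\varphi(4/2.85)>0.7$. Next, $S(F_{k+1},F_k)=k$, and
$4F_k>2.85\,\varphi^{k-1}$ holds for $k=5,6$, hence for all $k\geqslant5$.
Finally,
$|\Tor H_1(N_k)|=\varphi^{2k}+\varphi^{-2k}-2>2.85\,\varphi^{2k-3}$ for
$k\geqslant2$.
\end{proof}

\end{document}
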